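\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Schneider's conjecture at infinitely many primes]{Schneider's
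conjecture at infinitely many primes for some elliptic curves of rank 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are infinitely many elliptic curves over $\Q$ of rank
$2$ whose cyclotomic $p$-adic height pairing is non-degenerate for
infinitely many primes $p$. We also prove the analogous statement for any
number of independent sections of a non-isotrivial elliptic surface, at
almost all integral fibres.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$, and let $p$ be a prime of good
ordinary reduction. There is a canonical symmetric pairing
\[
\langle\ ,\ \rangle_p:E(\Q)\times E(\Q)\to\Q_p,
\]
the cyclotomic $p$-adic height pairing, and Schneider \cite{Sch82, Sch85}
conjectured that it is non-degenerate modulo torsion. Its determinant is the
regulator in the $p$-adic Birch and Swinnerton-Dyer conjecture. The
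N\'eron--Tate pairing is non-degenerate because it is positive definite, but
nothing is known to play the part of positivity over $\Q_p$.

Bertrand \cite{Ber82} proved the conjecture for curves of rank one with
complex multiplication, using $p$-adic transcendence theory. In higher rank
one has to show that a determinant is non-zero, and the evidence has been
computational. A given curve can be checked at a given prime \cite{MST06},
and Wuthrich \cite{Wut04} showed that for fixed $p$ such a check can be made
for many members of a family at once. We refer to \cite{Ban26} for a recent
account of the problem in rank two. As far as we know, no elliptic curve over
$\Q$ of rank at least two has been shown to satisfy the conjecture at
infinitely many primes. In this paper we show that such curves exist, and
that the primes can be taken to have upper density as close to one as we
wish.

We work with the regulator modulo $p$, and with a finite set $Z$ of fibres of
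an elliptic surface. The set $Z$ is held fixed while $p$ tends to infinity,
so equidistribution of the parameter modulo powers of $p$ is of no use.
Instead we construct a non-zero determinant which is divisible by a large
power of every prime at which many of the regulators vanish, and we compare
this with its size. Determinants have recently been used in this way by
Matsusaka \cite{Mat26} for finite zeta values, and by Bachmann \cite{Bac26}
for Wieferich and Wolstenholme primes. Our determinant comes from Stepanov's
method, in the form that Heath-Brown \cite{HB96} applied to the truncated
logarithm. We carry out that method in characteristic zero, so that one
construction serves for all primes in a long interval.

Two difficulties have to be overcome. The first is that the determinant must
be shown to be non-zero, although it cannot be evaluated. For this we use a
Wronskian argument at several points, of the kind familiar from Shidlovsky's
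lemma (see \cite{BB85}). The second is that the normalised regulator modulo
$p$ is not a function of the parameter $\tau$ modulo $p$, because it also
involves $(\tau^p-\tau)/p$. We remove this quantity by taking a resultant
between the fibres at $\tau+h$ and $\tau+h'$, and we use monodromy to see
that the resultant is not identically zero.

The paper is arranged as follows. In section \ref{sec:notation} we fix the
surface and recall the description of the height due to Coleman and Gross.
Section \ref{sec:zeros} contains the determinant argument. It concerns a
general linear differential system, and may be read on its own. In section
\ref{sec:frobenius} we introduce the system attached to the surface and its
sections, and study its monodromy and its Frobenius structure. Section
\ref{sec:heights} expresses the height pairing modulo $p^2$ in these terms.
The resultant is formed in section \ref{sec:shift}, and in section
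\ref{sec:schneider} we deduce the following two theorems. Densities of sets
of primes are natural densities relative to the set of all primes.

\begin{thmA}
Let $E$ be an elliptic curve over $\Q(t)$ with non-constant $j$-invariant,
let $P_1,\dots,P_r\in E(\Q(t))$ be linearly independent, and let
$\varepsilon>0$. For all integers $\tau$ outside a set of density zero, the
good ordinary primes $p$ of the fibre $E_\tau$ such that
\[
\det\bigl(\langle P_{i,\tau},P_{j,\tau}\rangle_p\bigr)_{i,j}\in p^r\Z_p^\times
\]
form a set of upper density at least $1-\varepsilon$.
\end{thmA}

Schneider's conjecture concerns the whole Mordell--Weil group, so to obtain
instances of it we need fibres whose rank is known exactly. Zywina
\cite{Zyw25} has found infinitely many of rank $2$. They form a sparse set,
but our estimates save a power of $\#Z$, which is enough to treat them.

\begin{thmB}
Let $\varepsilon>0$. There are infinitely many elliptic curves over $\Q$ of
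rank exactly $2$, with distinct $j$-invariants, each of which satisfies
Schneider's conjecture at a set of good ordinary primes of upper density at
least $1-\varepsilon$.
\end{thmB}

The proof does not identify any particular curve with this property, and it
gives no information about the lower density of the set of primes.

\section{Notation and assumptions}\label{sec:notation}

The height of a rational number $\tau$ is the larger of the absolute values
of its numerator and its denominator $\den(\tau)$. We always take $H\geq3$.
We write $\log_p$ for the Iwasawa logarithm, and for $u\in\Z_p^\times$ we put
$q(u)=(u^{p-1}-1)/p$, so that $q(u)\equiv-p^{-1}\log_pu\pmod p$ for odd $p$.

Except in section \ref{sec:zeros}, we fix $E$ and $P_1,\dots,P_r$ as in
Theorem A, with $r\geq1$, and an equation $y^2=F(x,t)$ for $E$ in which
$F\in\Z[t][x]$ is a monic cubic. Put $Q_j=2P_j$ and
\[
A_i=(P_i)-(-P_i),\qquad B_j=(Q_j)-(-Q_j).
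\]
Write $P_i=(x_i,y_i)$. The $2r$ points $P_i,Q_j$ have distinct
$x$-coordinates and non-zero $y$-coordinates. Choose a non-zero
$\Delta\in\Z[t]$ and a finite set of primes $S\supset\{2,3,5\}$, containing
those which divide the leading coefficient of $\Delta$, with the following
properties. The coordinates of the $2r$ points lie in
$\cO=\Z[1/S][t,1/\Delta]$; and their $y$-coordinates, the differences of
their $x$-coordinates, and the discriminant of $F$ are units of $\cO$. We
will enlarge $S$, and replace $\Delta$ by a multiple, finitely many times.
Let $U=\Spec\cO_\Q$. For $\tau\in U(\Q)$ we often use the same symbols for
points and divisors on $E$ and for their specialisations to $E_\tau$.

Suppose that $E_\tau$ has good ordinary reduction at $p$. We use the
construction of the height in \cite{CG89}, with the unit root splitting. It
gives the canonical pairing, by \cite{Col91} and \cite{MT83}. Thus
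\begin{equation}\label{eq:CG}
8\langle P_i,P_j\rangle_p=\int_{B_j}\tilde\nu_i
+\sum_{\ell\neq p}i_\ell(A_i,B_j)\log_p\ell .
\end{equation}
Here $i_\ell(A_i,B_j)\in\Q$ is the local intersection symbol at $\ell$, up to
a sign convention which will not matter, and the integral is a Coleman
integral. The form $\tilde\nu_i$ is the unique differential of the third kind
with residue divisor $A_i$ whose image under the Frobenius-equivariant
projection $H^1_{\rm dR}(E_\tau\setminus\{\pm P_i\})\to H^1_{\rm dR}(E_\tau)$
lies in the unit root line (see also \cite{Bes04, BB12}).

\begin{defn}
A prime $p$ is \emph{regular} for $\tau\in U(\Q)$ if $E_\tau$ has good
reduction at $p$, its trace of Frobenius satisfies $a_p(E_\tau)\not\equiv0,1
\pmod p$, and $\det(\langle P_i,P_j\rangle_p)\in p^r\Z_p^\times$. Otherwise
it is \emph{irregular}. We write $\underline d(\tau)$ for the lower density
of the set of primes which are irregular for $\tau$.
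\end{defn}

\section{Zeros modulo $p$}\label{sec:zeros}

\subsection{}
In this section $\Delta\in\Z[t]$ is any non-zero polynomial, $U$ is the
complement of its zeros in the affine line over $\Q$, and $N(t)$ is an
$m\times m$ matrix such that $\Delta N$ has entries in $\Q[t]$. Let $g(s,t)$
be the parallel transport from $t$ to $s$ for the connection
$v\mapsto v'+Nv$. It has entries in $\Q[t,1/\Delta][[s-t]]$, and
\[
g(t,t)=1,\qquad \partial_sg=-N(s)g,\qquad \partial_tg=gN(t).
\]
If we write $g=\sum_jg_j(s)(t-s)^j$, then $\Delta^jg_j$ is a polynomial
matrix of degree $O(j)$ with coefficients of absolute value $e^{O(j)}$.

\begin{defn}
We say that $N$ is \emph{admissible} if
\begin{itemize}
\item the connection has regular singularities, including at infinity,
\item the Zariski closure $G$ of its monodromy group is connected, and
\item the coefficients of the $\Delta^jg_j$ with $j\leq T$ have a common
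denominator of size $e^{O(T)}$ (Galochkin's condition).
\end{itemize}
\end{defn}

Assume from now on that $N$ is admissible. Constants may depend on $N$ and
$\Delta$. By a \emph{monomial} we mean a monomial in the entries of $g$.

Let $\cA_0=\Q[s,t,1/\Delta(s)\Delta(t)]$, let $\cA$ be the $\cA_0$-subalgebra
of $\Q[t,1/\Delta][[s-t]]$ generated by the entries of $g$, and let $\cA_K$
be the $\cA_0$-span of the monomials of degree at most $K$. The module
$\cA_K$ is stable under $\partial_s$ and $\partial_t$, so it is locally free.
Let $\rho_K$ be its rank.

\begin{lemma}\label{lem:fibres}
The fibre of $\cA_K$ at $(s,t)\in U(\C)^2$ is the space of polynomial
functions of degree at most $K$ on the set of parallel transports along all
paths from $t$ to $s$. Consequently $\cA$ is flat over $\cA_0$ with
geometrically integral fibres, and $\rho_K$ is a polynomial in $K$ for large
$K$.
\end{lemma}

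\begin{proof}
Let $X$ be an $m\times m$ matrix of indeterminates, and give
$\cA_0[X]_{\leq K}$ the connection for which substituting any branch of $g$
for $X$ is horizontal. It has regular singularities. Let $I_K$ be the kernel
of $\cA_0[X]_{\leq K}\to\cA_K$. The polynomials which vanish on all parallel
transports form a horizontal analytic subbundle, and this contains $I_K$ by
analytic continuation. By regularity the subbundle is algebraic
\cite[Chapter II]{Del70}, and its algebraic sections lie in $I_K\otimes\C$.
This proves the first assertion. The transports from $t$ to $s$ form a
translate of the monodromy group, so their Zariski closure is irreducible,
and $\rho_K$ is the Hilbert function of $G$.
\end{proof}

For a finite set of primes $S$, let $\A\subset\cA$ be the
$\Z[1/S]$-subalgebra generated by $s$, $t$, $1/\Delta(s)\Delta(t)$ and the
entries of $g$. Flatness and geometric integrality of fibres spread out, so
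we may choose $S$ such that $\A$ has both properties over
$\Z[1/S][s,t,1/\Delta(s)\Delta(t)]$. We also require that $\Delta N$ has
coefficients in $\Z[1/S]$ and that the leading coefficient of $\Delta$ is a
unit there. For $p\notin S$ put
\[
\A_p=\A/(p,\ s-t^p).
\]
This ring is flat over $\F_p[t,1/\Delta]$ with integral generic fibre, so it
is a domain. Let $\A_p(K,d)$ be the $\F_p$-span of the elements $t^i\mu$,
where $0\leq i\leq d$ and $\mu$ is a monomial of degree at most $K$.

For $\tau\in U(\Q)$, setting $s=\tau$ gives a homomorphism
$\ev_\tau:\cA\to\Q[[t-\tau]]$ which commutes with $\partial_t$. Suppose that
$p\notin S$, that $\tau\in\Z_p$ and that $\Delta(\tau)\in\Z_p^\times$. Then
$g_j(\tau)$ is $p$-integral for $j<p$. Since $t^p-\tau=(t-\tau)^p$ in
$\F_p[t]$, we obtain a homomorphism
\[
\ev_\tau:\A_p\to\F_p[t]/(t-\tau)^p .
\]

\begin{lemma}\label{lem:groebner}
There is a positive integer $c_1$ such that the following hold for all
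$K\geq2$.
\begin{enumerate}
\item There is an $\cA_0$-linear injection $\iota:\cA_K\to\cA_0^{\rho_K}$
which takes each monomial of degree at most $K$ to a vector of polynomials in
$s,t$ of degree at most $K^{c_1}$.
\item For all sufficiently large $p$ and all $d\geq0$,
\[
\rho_K(d+1)\leq\dim\A_p(K,d)\leq\rho_K(d+1+pK^{c_1}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a monic Gr\"obner basis, for a graded order, of the ideal of relations
among the entries of $g$ over $\Q(s,t)$. Let $\Theta\in\Z[s,t]$ be a common
denominator of its coefficients. The standard monomials form a basis of
$\A[1/\Theta]$ over $\Z[1/S][s,t,1/\Delta(s)\Delta(t)\Theta]$, and $\rho_K$
of them have degree at most $K$. Reducing a monomial of degree at most $K$ to
normal form takes at most $(K+1)^{m^2}$ steps. Each step introduces at most
one factor $\Theta$ into the denominator, and increases degrees by a bounded
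amount. So we may take $\iota$ to be the normal form multiplied by
$\Theta^{(K+1)^{m^2}}$.

For large $p$ we have $\Theta(t^p,t)\neq0$ in $\F_p[t]$, so the standard
monomials remain a basis of $\A_p\otimes\F_p(t)$. This gives the lower bound
in (2), and the reduction of $\iota$ gives the upper bound.
\end{proof}

\subsection{}
Fix $K\geq2$ and put $B=K^{c_1+1}$. Let $\cM\subset\cA$ be the
$\Q[t,1/\Delta]$-span of the elements $s^j\mu$ with $0\leq j<B$ and
$\deg\mu\leq K$. It is free of some rank $R$, it is stable under
$\partial_t$, and
\begin{equation}\label{eq:R}
B\rho_K\leq R\leq B(K+1)^{m^2}.
\end{equation}
Choose $R$ of the elements $s^j\mu$ which are independent over $\Q(t)$, and
call them $m_1,\dots,m_R$.

\begin{lemma}\label{lem:zero}
Let $Z\subset U(\Q)$ be finite with $\#Z>2B$, and let $T\geq R$. Let $P$ be a
non-zero $\Q$-linear combination of the $t^im_k$ with $0\leq i<n$. If
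$\ev_\tau(P)$ vanishes to order at least $T$ for every $\tau\in Z$, then
\[
(\#Z-2B)(T-R)\leq Rn+O_K(1).
\]
\end{lemma}

\begin{proof}
Suppose that $\ev_\tau(P)=0$. By analytic continuation in $t$ and Lemma
\ref{lem:fibres}, the section $P$ of $\cA_K$ vanishes along $s=\tau$, and so
does $\iota(P)$. But $\iota(P)$ is non-zero and has degree less than $2B$ in
$s$. Hence $\ev_\tau(P)\neq0$ for all but at most $2B$ elements of $Z$.

Put $P^{(j)}=(\Delta\partial_t)^jP$, and let $k\leq R$ be maximal such that
$P^{(0)},\dots,P^{(k-1)}$ are independent over $\Q(t)$. Let $\cM'$ be the
saturation of their span in $\cM$. It is stable under $\partial_t$. Let
$w\in\Q[t,1/\Delta]$ be the determinant of $P^{(0)},\dots,P^{(k-1)}$ in a
basis of $\cM'$, so that $w\cM'$ is contained in their span. If
$\ev_\tau(P)\neq0$, then $\ev_\tau(\cM')$ generates a non-zero ideal of
$\Q[[t-\tau]]$ which is stable under differentiation, and this must be the
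unit ideal. It follows that $w$ vanishes to order at least $T-R$ at every
such $\tau\in Z$.

Fix a basis of $\cM$ in which all the $s^j\mu$ have polynomial coordinates.
The coordinates of $P^{(0)},\dots,P^{(k-1)}$ are then polynomials of degree
at most $n+O_K(1)$. Some $k\times k$ minor of their matrix is non-zero. It
has degree at most $Rn+O_K(1)$ and is divisible by $w$ in $\Q[t,1/\Delta]$.
Counting its zeros proves the lemma.
\end{proof}

\begin{prop}\label{prop:zeros}
Let $C$ be a positive integer. There are constants $c>0$ and $0<\theta<1$
with the following property. Let $Z\subset U(\Q)$ be a non-empty finite set
of numbers of height at most $H$. Let $\cP$ be a set of sufficiently large
primes, and for each $p\in\cP$ let $\beta_p\in\A_p(C,Cp)$ be non-zero. Put
$Z_p=\{\tau\in Z:\ev_\tau(\beta_p)=0\}$. Then
\[
\limsup_{X\to\infty}\frac1{\pi(X)}\sum_{p\in\cP,\ p\leq X}\#Z_p
\leq c\,(\#Z)^{1-\theta}\log H .
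\]
\end{prop}

\begin{proof}
We may assume that $\#Z$ is large. Put $K=\lfloor(\#Z)^{3\theta}\rfloor$ and
$\epsilon=K^{-1/3}$. By \eqref{eq:R} we can choose $\theta$ so small that
\[
\epsilon\,\#Z\geq8B,\qquad \#Z\geq2RK .
\]
The constants $c_2,c_3,c_4$ below depend only on $N$, $\Delta$ and $C$. Terms
$O(1)$ may also depend on $Z$, which is fixed as $X\to\infty$.

Let $p\in\cP$, suppose that $p\leq X$ and $n\leq X$, and put $d=n+Bp$. Since
$\A_p$ is a domain, Lemma \ref{lem:groebner} shows that
\begin{align}
\dim\frac{\A_p(K,d)}{\beta_p\A_p(K-C,d-Cp)}
&\leq(\rho_K-\rho_{K-C})(d+1)+pK^{c_1}\rho_K+Cp\rho_{K-C}\notag\\
&\leq c_2RX/K.\label{eq:rank}
\end{align}
Here we used \eqref{eq:R} and the bound $\rho_K-\rho_{K-C}\ll\rho_K/K$, which
follows from Lemma \ref{lem:fibres}. We now take
\[
n=\lceil4c_2X/(\epsilon K)\rceil,\qquad D=Rn ;
\]
note that $n\leq X$, because $K$ is large.

Consider the matrix whose $D$ columns are indexed by the $t^im_k$ with $i<n$,
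and whose rows record the first $T$ coefficients of $\ev_\tau$ for each
$\tau\in Z$. By Lemma \ref{lem:zero} it has rank $D$ for some
\[
T=D/(\#Z-2B)+O(1),
\]
and this satisfies $T\leq n/K+O(1)$. Let $\mathfrak D$ be a non-zero
$D\times D$ minor. By Galochkin's condition, the entries in any one row have
a common denominator, and absolute values, bounded by $H^{c_3(n+B+KT)}$. So
for large $X$ some positive integer multiple of $\mathfrak D$ is an integer
of absolute value at most $H^{c_4Dn}$.

Now suppose that $p\in\cP$, that $T<p\leq X$, and that
$\#Z_p\geq\epsilon\,\#Z$. The matrix is $p$-integral. The minor omits at most
$2BT+O(1)$ rows, so the number of its rows which come from points of $Z_p$ is
at least
\[
(\epsilon\,\#Z-2B)T-O(1)\geq\epsilon D/2 .
\]
Modulo $p$, the entries of a column in these rows depend only on the image of
$t^im_k$ in the quotient in \eqref{eq:rank}. These rows therefore have rank
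at most $c_2RX/K\leq\epsilon D/4$ modulo $p$, and so
$v_p(\mathfrak D)\geq\epsilon D/4$.

It follows that the sum of $\log p$ over all such primes is at most
$4c_4n\epsilon^{-1}\log H$. The primes $p\leq T$ add only $O(n)$ to this sum.
Hence the primes $p\in\cP$ with $\#Z_p\geq\epsilon\,\#Z$ have upper density
\[
\ll\frac{\log H}{\epsilon^2K}=\epsilon\log H .
\]
The remaining primes contribute at most $\epsilon\,\#Z$ to the average in the
statement, and $\epsilon\ll(\#Z)^{-\theta}$.
\end{proof}

\section{Monodromy and Frobenius}\label{sec:frobenius}

\subsection{}
We return to the notation of section \ref{sec:notation}. Let
$\cB=\cO[x,1/F,1/\prod_i(x-x_i)]$, and put
\[
V=\Bigl(\cB_\Q\frac{dx}y\oplus\cO_\Q^r\Bigr)\Big/
\bigl\{\bigl(df,(f(Q_j))_j\bigr):f\in y\cB_\Q\bigr\},
\]
where $d$ is the differential along the fibres. This is the part of the
relative de Rham cohomology $H^1(E\setminus\{\pm P_i\}_i,\{\pm Q_j\}_j)$ on
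which $[-1]$ acts as $-1$. It is free over $\cO_\Q$. A basis is given by the
standard vectors $e_1,\dots,e_r$ of $\cO_\Q^r$ and the forms
\[
\eta=\frac{x\,dx}y,\qquad\omega=\frac{dx}y,\qquad
\nu_i=\frac{y_i\,dx}{(x-x_i)y}\quad(1\leq i\leq r).
\]
The residue divisor of $\nu_i$ is $A_i$. The Gauss--Manin connection is
\[
\nabla(f\,dx,c)=\bigl(\partial_tf\,dx,\ (c_j'-f(Q_j)\,x(Q_j)')_j\bigr).
\]
Let $N$ be its matrix. We may assume that $\Delta N$ has entries in
$\Z[1/S][t]$.

The submodules $W_0=\langle e_j\rangle$ and
$W_1=\langle e_j,\eta,\omega\rangle$ are horizontal. The given bases of $W_0$
and $V/W_1$ are horizontal, and $\cH=W_1/W_0$ is $H^1_{\rm dR}(E)$. Thus $V$
and its dual are successive extensions of Gauss--Manin connections of smooth
proper families. They therefore have regular singularities and satisfy
Galochkin's condition \cite[Chapters IV and V]{And89}.

Let $\Xi$ be the endomorphism of $V$ which kills $W_1$ and takes $\nu_i$ to
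$e_i$.

\begin{lemma}\label{lem:monodromy}
Let $G_V$ be the Zariski closure of the monodromy group of $V$ at any point
of $U(\C)$. Then $G_V$ maps onto $\SL(\cH)$ with unipotent kernel, and its
commutator subgroup contains $1+w\Xi$ for every $w\in\C$.
\end{lemma}

\begin{proof}
The first assertion holds because $j$ is not constant. Let $G_0$ be the
kernel. For $\gamma\in G_0$ define $v_i(\gamma)\in\cH$ and
$\chi_j(\gamma)\in\cH^\vee$ by
\[
v_i(\gamma)=(\gamma-1)\nu_i\bmod W_0,\qquad
(\gamma-1)|_{W_1}=\sum_j\chi_j(\gamma)e_j .
\]
The map $v_i$ is the restriction of a cocycle which represents the
Abel--Jacobi class of $A_i$ in $H^1(\pi_1(U(\C)),\cH)$. By Poincar\'e
duality, $\chi_j$ is obtained in the same way from $B_j$, which is linearly
equivalent to $2A_j$. Cohomologous cocycles agree on $G_0$. Hence
$\chi_j(\gamma)=c\,(v_j(\gamma),\,\cdot\,)$, where $(\ ,\ )$ is the cup
product and $c\neq0$ is a constant.

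The classes of $A_1,\dots,A_r$ are linearly independent, by Manin's theorem
of the kernel (\cite{Man63}; see also \cite{CZ79}). Since
$H^1(\SL(\cH),\cH)=0$, the equivariant homomorphisms $v_i:G_0\to\cH$ are
linearly independent. Since $\cH$ is irreducible,
$(v_1,\dots,v_r):G_0\to\cH^r$ is then surjective.

Fix $i$ and $v,v'\in\cH$. Choose $\gamma,\gamma'\in G_0$ whose images in
$\cH^r$ are $v,v'$ in the $i$-th place and zero elsewhere. Their commutator
is $1+[\gamma-1,\gamma'-1]$. It takes $\nu_i$ to $\nu_i+2c\,(v,v')e_i$ and
fixes the other basis vectors. A product of $r$ such commutators gives
$1+w\Xi$.
\end{proof}

\subsection{}
Let $p\notin S$, and let $\sigma$ be the endomorphism $t\mapsto t^p$ of the
$p$-adic completion of $\cO$. We use the lift of Frobenius from
\cite{Ked01, Hub08}, given by
\[
\varphi(x)=x^p,\qquad
\varphi(y)=y^p\Bigl(1+\frac{F(x^p,t^p)-F(x,t)^p}{F(x,t)^p}\Bigr)^{1/2}.
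\]
It maps the fibre at $t$ to the fibre at $t^p$, and it acts on $V$ by
\[
(\xi,c)\mapsto\Bigl(\varphi^*\xi^\sigma,\
\Bigl(c_j^\sigma+\int_{Q_j^\sigma}^{\varphi(Q_j)}\xi^\sigma\Bigr)_j\Bigr).
\]
The integrals are taken within a residue disc, and the convergence of the
reduction to our basis is recalled in the proof of Lemma \ref{lem:divided}.
Let $\Phi(t)$ be the matrix of this map. As usual, the chain rule gives
\begin{equation}\label{eq:horizontal}
\Phi'+N\Phi=pt^{p-1}\Phi N(t^p).
\end{equation}
Suppose that $\tau\in\Z_p$ and $\Delta(\tau)\in\Z_p^\times$. By Taylor's
formula, the transport $g(\tau^p,\tau)$ is induced by the isomorphism between
the weak completions of the two affine fibres which preserves $x$ and reduces
to the identity. So the Frobenius endomorphism of the fibre $V_\tau$ has
matrix
\begin{equation}\label{eq:fibre}
\Phi_\tau=\Phi(\tau)\,g(\tau^p,\tau).
\end{equation}

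Let $\Pi$ be the diagonal matrix which is $1$ on $e_j,\eta$ and $p$ on
$\omega,\nu_i$. Put $\Psi=\Phi\Pi^{-1}$ and $\Psi_\tau=\Phi_\tau\Pi^{-1}$.
Let $\kappa$ be the block of $N$ which maps $\langle\omega,\nu_i\rangle$ to
$\langle e_j,\eta\rangle$, extended by zero. Then $\kappa^2=0$,
$\Xi\kappa=0$, and $p\Pi N\Pi^{-1}\equiv\kappa\pmod p$.

\begin{lemma}\label{lem:divided}
The matrix $\Psi$ is $p$-integral, and $\Xi\Psi=\Xi$. Modulo $p$, each entry
of $\Psi$ is a polynomial of degree $O(p)$ divided by $\Delta^{O(p)}$, where
the constants are independent of $p$. Furthermore
\[
\Psi'+N\Psi\equiv t^{p-1}\Psi\kappa(t^p),\qquad
\Psi_\tau\equiv\Psi(\tau)\Bigl(1-\frac{\tau^p-\tau}p\,\kappa(\tau)\Bigr)
\pmod p .
\]
\end{lemma}

\begin{proof}
Let $\xi$ be one of $\eta,\omega,\nu_i$. Expand $1/\varphi(y)$ by the
binomial series, and expand $1/(x^p-x_i^\sigma)$ about $1/(x-x_i)^p$. This
gives
\[
\varphi^*\xi^\sigma=p\sum_{k\geq0}p^k\xi_k,
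\]
where $\xi_k$ is a $p$-integral odd rational form. Its poles lie at the
$2$-torsion points and the $\pm P_i$, and have order at most $(2k+1)p+1$. If
$\xi\neq\eta$, the poles of $\xi_0$ have order at most $p$.

Write $\xi_k$ as $df_k$ plus a combination of $\eta,\omega,\nu_i$. If the
poles of $\xi_k$ have order at most $p^{e+1}$, then $f_k$ and the
coefficients of the combination become $p$-integral after multiplication by
$p^e$ (compare \cite[Lemmas 2 and 3]{Ked01}). Indeed, integrating the polar
parts term by term involves division only by integers less than $p^{e+1}$.
After multiplication by $p^e$, the resulting polar parts are those of a
$p$-integral odd function, up to a simple pole at infinity. Subtracting its
differential leaves a $p$-integral combination of $\eta,\omega,\nu_i$.

We may take $e=1$ for $k\leq1$, and $e=0$ if $k=0$ and $\xi\neq\eta$. For
$k\geq2$ we may take $e\leq k-1$ and $e=O(\log k)$, because $p\geq7$. The
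integrals from $Q_j^\sigma$ to $\varphi(Q_j)$ are power series in
$x(Q_j)^p-x(Q_j)^\sigma$; they are divisible by $p$, and are congruent to
their linear terms modulo $p^2$. Hence $\Psi$ is $p$-integral, and only
$\xi_0$, $\xi_1$ and these linear terms contribute to it modulo $p$.

The coefficients of $\xi_0$ and $\xi_1$, and the linear terms, are
polynomials of degree $O(p)$ in $t$ divided by
$\Delta(t)^{O(p)}\Delta(t^p)^{O(1)}$. Partial fractions and the usual
reduction of pole orders take $O(p)$ successive steps. Each step forms linear
combinations whose coefficients are rational multiples of elements of a fixed
finite subset of $\cO$. This proves the bound on degrees.

The identity $\Xi\Psi=\Xi$ says that $\varphi^*$ multiplies residues by $p$.
The two congruences follow from \eqref{eq:horizontal} and \eqref{eq:fibre},
since $g(\tau^p,\tau)\equiv1-(\tau^p-\tau)N(\tau)\pmod{p^2}$.
\end{proof}

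\section{Heights modulo $p^2$}\label{sec:heights}

\subsection{}
We begin with the term at $p$ in \eqref{eq:CG}. For a matrix $Y$ acting on
our basis, name some of its entries as follows:
\begin{align*}
Y\eta&=a\eta+b\omega+\textstyle\sum_j\alpha_je_j,\\
Y\omega&=a'\eta+b'\omega+\textstyle\sum_j\alpha'_je_j,\\
Y\nu_i&=\nu_i+a_i\eta+b_i\omega+\textstyle\sum_j\gamma_{ij}e_j .
\end{align*}
All the matrices $Y$ that we use have this shape. When $1-a$ is invertible,
define an $r\times r$ matrix $L(Y)$ by
\[
L(Y)_{ij}=-2\gamma_{ij}+2u_i\alpha_j'-\frac{2(a_i-u_ia')\alpha_j}{1-a},
\qquad u_i=\frac{ab_i-ba_i}{1-a}.
\]
The entries of $(1-a)^2L(Y)$ are fixed polynomials in the entries of $Y$, and
\begin{equation}\label{eq:translate}
L(Y+w\Xi)=L(Y)-2w\cdot1_r .
\end{equation}

\begin{lemma}\label{lem:atp}
Suppose that $p\notin S$, $\tau\in\Z_p$, $\Delta(\tau)\in\Z_p^\times$ and
$a_p(E_\tau)\not\equiv0,1\pmod p$. Then $p^{-1}\int_{B_j}\tilde\nu_i$ lies in
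$\Z_p$ and is congruent to $L(\Psi_\tau)_{ij}$ modulo $p$.
\end{lemma}

\begin{proof}
Use the above notation for $Y=\Psi_\tau$. Frobenius has trace $a_p(E_\tau)$
and determinant $p$ on $\cH$, so $a\equiv a_p(E_\tau)$ and $ab'-a'b=1$. The
unit root line reduces to the line spanned by $a\eta+b\omega$.

Write $\tilde\nu_i=\nu_i-\tilde u_i\omega$. The condition defining
$\tilde\nu_i$ is that the vector
\begin{align*}
w_i&=(p^{-1}\Phi_\tau-1)\tilde\nu_i\\
&=(a_i-\tilde u_ia')\eta+(b_i-\tilde u_i(b'-1))\omega
+\sum_j(\gamma_{ij}-\tilde u_i\alpha_j')e_j
\end{align*}
maps into the unit root line of $\cH$. This is a linear equation for
$\tilde u_i$ over $\Z_p$, whose reduction is $ab_i-ba_i=\tilde u_i(1-a)$. So
$\tilde u_i\in\Z_p$ and $\tilde u_i\equiv u_i$.

The formula $I_j(\xi,c)=\frac12\int_{B_j}\xi-c_j$ defines a linear form on
$V_\tau$. It is invariant under $\Phi_\tau$, by the Frobenius equivariance of
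Coleman integration. We have $I_j(e_k)=-\delta_{jk}$, and $1-\Phi_\tau$ is
invertible over $\Z_p$ on $\cH$, so $I_j(\eta)$ and $I_j(\omega)$ lie in
$\Z_p$. The equations $I_j(\omega)=pI_j(Y\omega)$ and $I_j(\eta)=I_j(Y\eta)$
now give
\[
I_j(\omega)\equiv0,\qquad I_j(\eta)\equiv-\alpha_j/(1-a)\pmod p .
\]
Therefore $2I_j(w_i)\equiv L(Y)_{ij}$. On the other hand, invariance gives
$2I_j(w_i)=(p^{-1}-1)\int_{B_j}\tilde\nu_i$.
\end{proof}

\subsection{}
The terms away from $p$ are handled as in Tate's study of the real height in
families \cite{Tat83}. Write $i_\ell(\tau)$ for the matrix
$(i_\ell(A_i,B_j))_{i,j}$ on $E_\tau$.

\begin{lemma}\label{lem:away}
After enlarging $S$ and replacing $\Delta$ by a multiple, there are divisors
$f_1,\dots,f_e\in\Z[t]$ of $\Delta$ and matrices $\mu_0,\dots,\mu_e\in
M_r(\Q)$ with the following property. For $\tau\in U(\Q)$ put
\[
c_\ell(\tau)=i_\ell(\tau)-\mu_0v_\ell(\den\tau)
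-\sum_{k=1}^e\mu_kv_\ell(f_k(\tau)).
\]
Then $c_\ell(\tau)=0$ for $\ell\notin S$, and $(c_\ell(\tau))_{\ell\in S}$
takes at most $O((\log H)^{O(1)})$ values as $\tau$ ranges over the numbers
of height at most $H$.
\end{lemma}

\begin{proof}
Let $\cE\to\PP^1_\Q$ be a regular projective model of $E$. Extend $A_i$ to a
$\Q$-divisor $\tilde A_i$ which has degree zero on every component of every
fibre. Let $\Delta$ vanish at all finite points below its vertical part, and
on the finite part of the support of the $\Q$-divisor
\[
D_{ij}=Q_j^*\tilde A_i-(-Q_j)^*\tilde A_i
\]
on $\PP^1$. After enlarging $S$, the surface, the sections and the divisors
spread out over $\Z[1/S]$. We may assume that $\cE$ is smooth over $\Z[1/S]$,
that $\tilde A_i$ still has degree zero on all components of all fibres, and
that $D_{ij}$ is the closure of its generic fibre.

Let $\ell\notin S$, and regard $\tau$ as a $\Z_\ell$-point of $\PP^1$. Pull
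$\tilde A_i$ back to a regular model of $E_\tau$ which dominates $\tau^*\cE$.
By the projection formula it has degree zero on every component of the
special fibre. So $i_\ell(A_i,B_j)$ is, up to the fixed sign, the
intersection number of $\tau$ with $D_{ij}$ at $\ell$. The point at infinity
has intersection number $v_\ell(\den\tau)$ with $\tau$. The closed point
defined by a primitive irreducible $f\in\Z[t]$ has intersection number
$v_\ell(f(\tau))+\deg(f)\,v_\ell(\den\tau)$. This gives the $f_k$ and
$\mu_k$, and proves the first assertion.

For $\ell\in S$ we have
$i_\ell(A_i,B_j)=\pm2(\lambda(Q_j-P_i)-\lambda(Q_j+P_i))$, where $\lambda$ is
the N\'eron function for $v_\ell$. On a minimal Weierstrass model,
$\lambda(P)$ is $\frac12\max(0,-v_\ell(x(P)))$ plus a term determined by the
valuation of the discriminant, the Kodaira symbol and the component met by
$P$ (see \cite[Chapter VI]{Sil94}). For our points the first term, the
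valuation of the discriminant and the number of components are all
$O(\log H)$. So are $v_\ell(\den\tau)$ and $v_\ell(f_k(\tau))$. This proves
the second assertion.
\end{proof}

From now on $S$ and $\Delta$ are fixed. We call
$(\den\tau,(c_\ell(\tau))_{\ell\in S})$ the \emph{type} of $\tau$. Combining
\eqref{eq:CG} with Lemmas \ref{lem:atp} and \ref{lem:away} gives the
following formula.

\begin{corollary}\label{cor:formula}
Let $\tau\in U(\Q)$. For all sufficiently large $p$ with
$a_p(E_\tau)\not\equiv0,1\pmod p$, we have
\[
\frac8p\bigl(\langle P_i,P_j\rangle_p\bigr)_{i,j}\equiv
L(\Psi_\tau)-\sum_{k=1}^e\mu_k\,q(f_k(\tau))+C_p\pmod p,
\]
where both sides are $p$-integral, and where
\[
C_p=\frac1p\Bigl(\mu_0\log_p\den\tau
+\sum_{\ell\in S}c_\ell(\tau)\log_p\ell\Bigr)
\]
depends only on $p$ and the type of $\tau$.
\end{corollary}

\section{Shifting the parameter}\label{sec:shift}

\subsection{}
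We now write the right hand side of Corollary \ref{cor:formula} in terms of
the maps $\ev_\tau$ of section \ref{sec:zeros}. For $f=f_k$ put
$\Lambda_f=\log(f(s)/f(t))$. This is an entry of the parallel transport for
\[
N_f=\begin{pmatrix}0&-f'/f\\0&0\end{pmatrix}.
\]
Let $\A_p$ be the ring attached to any admissible system which has $V$ and
the $N_{f_k}$ as direct summands, and let $g$ denote the transport for $V$.
With $z$ an indeterminate, define over $\A_p[z]$
\[
\widetilde\Psi(z)=g\,\Psi(t)\,(1-z\kappa(s)),\qquad
\tilde q_f(z)=\frac{f(t)^p-f(t^p)}{p\,f(t)^p}+\Lambda_f+z\frac{f'(s)}{f(s)} .
\]
Here $\Psi(t)$ and the first term of $\tilde q_f$ are reduced modulo $p$. For
$\tau\in\Z_p$ put
\[
z_\tau=\frac{t^p-\tau-(t-\tau)^p}p\in\F_p[t]/(t-\tau)^p .
\]

\begin{lemma}\label{lem:specialise}
Whenever $\ev_\tau$ is defined on $\A_p$, we have
\[
(\ev_\tau\widetilde\Psi)(z_\tau)=\Psi_\tau,\qquad
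(\ev_\tau\tilde q_f)(z_\tau)=q(f(\tau))
\]
in $\F_p[t]/(t-\tau)^p$.
\end{lemma}

\begin{proof}
At $t=\tau$ the element $z_\tau$ takes the value $(\tau^p-\tau)/p$. So both
identities hold at $t=\tau$, by Lemma \ref{lem:divided} and the congruence
$f(\tau^p)\equiv f(\tau)+(\tau^p-\tau)f'(\tau)\pmod{p^2}$. It remains to
check that the derivatives of the left hand sides vanish modulo
$(t-\tau)^{p-1}$. To this precision $z_\tau'=t^{p-1}$ and $t^p=\tau$. By
Lemma \ref{lem:divided}, the first derivative is
\[
t^{p-1}g\Psi\kappa(\tau)(1-z_\tau\kappa(\tau))-t^{p-1}g\Psi\kappa(\tau),
\]
which is zero because $\kappa^2=0$. The second is
\[
\Bigl(\frac{f'}f-t^{p-1}\frac{f'(\tau)}{f(\tau)}\Bigr)-\frac{f'}f
+t^{p-1}\frac{f'(\tau)}{f(\tau)}=0. \qedhere
\]
\end{proof}

The point of this lemma is that $z_\tau$ does not depend on the surface. We
can therefore eliminate it by using two surfaces at once.

\subsection{}
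Only finitely many $\tau\in U(\Q)$ give a fibre with complex multiplication.
Let $U^*$ be the set of the remaining ones.

\begin{prop}\label{prop:pair}
Let $h_1,h_2$ be integers such that $\Delta(t+h_1)$ and $\Delta(t+h_2)$ have
no common zero. There are constants $c,\theta>0$ with the following property.
Let $Z$ be a set of rational numbers of height at most $H$, all with the same
denominator, such that $Z+h_1$ and $Z+h_2$ lie in $U^*$. Let $n_p$ be the
number of $\tau\in Z$ such that $p$ is irregular for both $\tau+h_1$ and
$\tau+h_2$. Then
\[
\limsup_{X\to\infty}\frac1{\pi(X)}\sum_{p\leq X}n_p
\leq c(\log H)^c(\#Z)^{1-\theta}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:away} we may divide $Z$ into $O((\log H)^{O(1)})$ parts,
and so assume that $Z$ is non-empty and that the types of $\tau+h_1$ and of
$\tau+h_2$ are constant on it. Let $\cP$ be the set of sufficiently large
primes such that $a_p(E_{\tau+h_i})\not\equiv0,1\pmod p$ for all $\tau\in Z$
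and $i=1,2$. For $p\geq7$ the excluded congruences force $a_p\in\{0,1\}$, by
the Hasse bound. So $\cP$ has density one, by \cite{Ser81}.

Apply the constructions of section \ref{sec:frobenius} to the two surfaces
obtained from $E$ by substituting $t+h_i$ for $t$, using the lift
$t\mapsto t^p$ in both cases. Let $V_1,V_2$ be their connections. Consider
the direct sum of $V_1$, $V_2$ and the systems $N_f$ for all $f=f_k(t+h_i)$,
and let $G$ be the Zariski closure of its monodromy group.

The fundamental group of the base is generated by loops around the zeros of
the two polynomials $\Delta(t+h_i)$. Those for $i=1$ generate the monodromy
group of $V_1$ and act trivially on $V_2$, and vice versa. By Lemma
\ref{lem:monodromy}, $G$ is an extension of $\SL_2\times\SL_2$ by a unipotent
group. So $G$ is connected, and the system is admissible. The monodromy of
the $N_f$ is abelian. Taking commutators, we see that $G$ contains the
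element which is $1+w\Xi$ on $V_1$ and the identity on all the other
summands.

Let $g_i$ be the transport for $V_i$. Since $\Xi g_1=\Xi$, we have
$(1+w\Xi)g_1=g_1+w\Xi$. By Lemma \ref{lem:fibres}, there is therefore a
homomorphism $\cA\to\cA[w]$ which takes $g_1$ to $g_1+w\Xi$ and fixes all the
other generators, including $s$ and $t$. It maps $\A$ into $\A[w]$, so it
induces
\[
\psi:\A_p\to\A_p[w].
\]
This map is injective, because setting $w=0$ recovers the identity.

Fix $p\in\cP$. For $i=1,2$, let $\widetilde\Psi_i(z)$ be the matrix
$\widetilde\Psi(z)$ for $V_i$. Let $\tilde a_i$ be the coefficient of $\eta$
in $\widetilde\Psi_i(z)\eta$. It does not involve $z$, since $\kappa\eta=0$.
It is not equal to $1$, since $\ev_\tau(\tilde a_i)=a_p(E_{\tau+h_i})$ for
$\tau\in Z$. Define $R_i\in\A_p[z]$ by
\[
R_i(z)=(1-\tilde a_i)^{2r}\det\Bigl(L(\widetilde\Psi_i(z))
-\sum_k\mu_k\,\tilde q_{f_k(t+h_i)}(z)+C_{p,i}\Bigr),
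\]
where $C_{p,i}$ is the matrix $C_p$ for the common type of the elements of
$Z+h_i$. By Corollary \ref{cor:formula} and Lemma \ref{lem:specialise}, if
$\tau\in Z$ and $p$ is irregular for $\tau+h_i$, then
\begin{equation}\label{eq:root}
(\ev_\tau R_i)(z_\tau)=0 .
\end{equation}

We claim that $R_1$ and $R_2$ are non-zero, and are coprime over the fraction
field of $\A_p$. We have $\psi(R_2)=R_2$. Since $\Xi\Psi=\Xi$ and
$\Xi\kappa=0$, we also have $\psi(\widetilde\Psi_1)=\widetilde\Psi_1+w\Xi$.
By \eqref{eq:translate}, $\psi(R_1)$ has degree $r$ in $w$, with leading
coefficient
\[
(-2)^r(1-\tilde a_1)^{2r},
\]
which is non-zero and independent of $z$. In particular $R_1\neq0$, and by
symmetry $R_2\neq0$. If $z_0$ is a root of $R_2$ in an algebraic closure of
the fraction field, then $\psi(R_1)(z_0)$ is a non-zero polynomial in $w$. So
$\psi(R_1)$ and $\psi(R_2)$ have no common root. As $\psi$ is injective, it
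preserves degrees in $z$ and commutes with forming the resultant. The claim
follows.

Let $\beta$ be the resultant of $R_1$ and $R_2$; if one of them has degree
zero, let $\beta$ be that one instead. Then $\beta$ is a non-zero element of
$\A_p$ which lies in the ideal $(R_1,R_2)$ of $\A_p[z]$. By \eqref{eq:root},
$\ev_\tau(\beta)=0$ for every $\tau$ counted by $n_p$.

Finally, $\beta$ is a polynomial of bounded degree, with coefficients in
$\F_p$, in the entries of the transport matrices and in a bounded number of
rational functions of $t$. By Lemma \ref{lem:divided} and the definition of
$\tilde q_f$, each of these functions is a polynomial of degree $O(p)$
divided by $(\Delta(t+h_1)\Delta(t+h_2))^{O(p)}$. Clearing denominators, we
obtain a non-zero $\beta_p\in\A_p(C,Cp)$, with $C$ independent of $p$ and
$Z$. Proposition \ref{prop:zeros} completes the proof.
\end{proof}

\begin{corollary}\label{cor:shifts}
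Let $h_1,\dots,h_J$ be integers such that no two of the $\Delta(t+h_j)$ have
a common zero. Let $Z$ be a set of at least $H^{1/2}$ rational numbers of
height at most $H$, all with the same denominator, such that each $Z+h_j$
lies in $U^*$. Then, as $H\to\infty$,
\[
\frac1{J\,\#Z}\sum_{\tau\in Z}\sum_{j=1}^J\underline d(\tau+h_j)
\leq\frac1J+o(1).
\]
\end{corollary}

\begin{proof}
Fix $p$ and $\tau$, and let $k$ be the number of $j$ such that $p$ is
irregular for $\tau+h_j$. Then $k\leq1+\binom k2$. Average this inequality
over $\tau\in Z$ and $p\leq X$, and apply Proposition \ref{prop:pair} to each
pair of shifts. The result follows, because a finite sum of lower limits is
at most the lower limit of the sum.
\end{proof}

\section{Schneider's conjecture}\label{sec:schneider}

\subsection{}
Fix a positive integer $h$ which exceeds the distance between any two complex
zeros of $\Delta$, and put $h_j=(j-1)h$. For every $J$, these shifts satisfy
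the hypothesis of Corollary \ref{cor:shifts}. The primes which are regular
for $\tau$ have upper density $1-\underline d(\tau)$, so the next result
contains Theorem A.

\begin{thm}
For every $\varepsilon>0$, the integers $\tau\in U^*$ with
$\underline d(\tau)>\varepsilon$ form a set of density zero.
\end{thm}

\begin{proof}
Fix $J$. Let $Z$ consist of the integers $\tau$ with $|\tau|\leq H$ such that
all the $\tau+h_j$ lie in $U^*$. Each $Z+h_j$ differs from $Z$ in a bounded
number of elements. By Corollary \ref{cor:shifts}, the average of
$\underline d$ over $Z$ is therefore at most $1/J+o(1)$. Since $J$ is
arbitrary, the mean value of $\underline d$ over the integers in $U^*$ is
zero.
\end{proof}

\subsection{}
To prove Theorem B we take $E$ to be
\[
y^2=x^3-5(t+16)x^2+4(t+16)(t+25)x .
\]
Its $j$-invariant is not constant, and the points $P_1=(t+16,6(t+16))$ and
$P_2=(36,12(t-2))$ are independent \cite[\S1.1]{Zyw25}. We use the following
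two theorems.
\begin{itemize}
\item (Zywina \cite[Theorem 1.2]{Zyw25}.) Let $m,n$ be positive integers such
that $m$, $m+16n^2$ and $m+25n^2$ are primes congruent to $11$ modulo $24$.
Then $E_{m/n^2}(\Q)$ has rank $2$.
\item (Tao and Ziegler \cite{TZ08}, in the form stated in
\cite[\S1.1]{TZ14}.) Let $G_1,\dots,G_k\in\Z[n]$ vanish at $0$, let
$\delta,\epsilon>0$, and let $H$ be sufficiently large. Then any set of at
least $\delta\pi(H)$ primes up to $H$ contains $m+G_1(n),\dots,m+G_k(n)$ for
some integers $m$ and $n$ with $0<n<H^\epsilon$.
\end{itemize}

\begin{thm}
For every $\varepsilon>0$ there are infinitely many $\tau\in U^*$ such that
$E_\tau(\Q)$ has rank $2$ and $\underline d(\tau)\leq\varepsilon$.
\end{thm}

\begin{proof}
Fix $J>3/\varepsilon$, and let $H$ be large. Let $\mathcal Q$ be the set of
primes up to $H$ which are congruent to $11$ modulo $24$, so that
$\#\mathcal Q\sim\pi(H)/8$. Let $\mathcal Q_0$ be the set of
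$m\in\mathcal Q$ for which there is an $n$ with $0<n<H^{1/10}$ and
\begin{equation}\label{eq:pattern}
m+(h_j+e)n^2\in\mathcal Q\qquad(1\leq j\leq J,\quad e\in\{0,16,25\}).
\end{equation}
Since $h_1=0$, the number $m$ is itself a member of this pattern. So
$\mathcal Q\setminus\mathcal Q_0$ contains no such pattern, and by the
theorem of Tao and Ziegler it has fewer than $\pi(H)/16$ elements. Hence
there is a single $n$ for which \eqref{eq:pattern} holds for at least
$H^{4/5}$ primes $m$. None of them divides $n$, because $m+16n^2$ is prime.

Let $Z$ be the set of the corresponding numbers $\tau=m/n^2$, omitting the
boundedly many for which some $\tau+h_j$ is not in $U^*$. They have height at
most $H$ and denominator $n^2$. By Zywina's theorem, $E_{\tau+h_j}(\Q)$ has
rank $2$ for all $\tau\in Z$ and all $j$. By Corollary \ref{cor:shifts}, at
least half of the pairs $(\tau,j)$ satisfy
$\underline d(\tau+h_j)\leq3/J<\varepsilon$. These pairs give at least
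$\#Z/2$ distinct parameters, and this number tends to infinity with $H$.
\end{proof}

Let $\tau$ be as in the theorem and let $p$ be regular for $\tau$. The
pairing is non-degenerate on the span of $P_1$ and $P_2$, which is therefore
all of $E_\tau(\Q)\otimes\Q$. So Schneider's conjecture holds for $E_\tau$ at
$p$. Each value of the $j$-invariant occurs for only finitely many $\tau$,
and Theorem B follows.

Finally, the span of $P_1$ and $P_2$ has finite index in $E_\tau(\Q)$, and
this index does not depend on $p$. So for all but finitely many of these
primes, the $p$-adic regulator of the full Mordell--Weil group has valuation
exactly $2$.

\end{document}
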